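\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=2.5cm]{geometry}

\newcommand{\F}{\mathbb F}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Pro}{\mathbb P}
\newcommand{\SSS}{\mathbb S}
\newcommand{\B}{\mathbb B}
\newcommand{\D}{\mathbb D}
\newcommand{\Cut}{\mathscr C}
\newcommand{\Ell}{\mathscr E}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\dint}{\,\mathrm d}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\conv}{conv}
\renewcommand{\Re}{\operatorname{Re}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rmk}[thm]{Remark}

\begin{document}

\title{The cut polytope fills almost all of the elliptope}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cut polytope, the convex hull of the $n\times n$ correlation matrices of rank one, contains asymptotically all of the volume of the set of correlation matrices. The missing proportion decays faster than every power of $n$. This determines the volume of the cut polytope up to a factor $1+o(1)$. The same holds over the complex numbers and the quaternions. The result follows from a sharp threshold for random Gram matrices: in the real case, $n$ random unit vectors in $\R^N$ have, with high probability, the correlations of $n$ random signs as soon as $N\ge n$. As applications we obtain a probabilistic representation of the uniform distribution on the cut polytope and the thresholds for its intersections with Schatten balls.
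\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and main result}

How much of a high-dimensional convex body is left after a second one has been removed? For $\ell_p^n$-balls this question was answered by Schechtman and Zinn \cite{SZ} and by Schechtman and Schmuckenschl\"ager \cite{SS}. Kabluchko, Prochno and Th\"ale \cite{KPT} treated the Schatten balls $\B_{p,\beta}^n$ of self-adjoint matrices, for which they found the asymptotic volume radius and the intersection thresholds. Refinements appear in \cite{Son,ST,WZ}. Schatten balls are invariant under conjugation, so their volume is an integral over eigenvalues. Much less is known about matrix bodies without this symmetry. We study the best known pair of such bodies.

Let $\beta\in\{1,2,4\}$, and let $\F$ be, accordingly, $\R$, $\mathbb C$ or the quaternions. In the space $\mathscr H_n(\F)$ of self-adjoint $n\times n$ matrices consider
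\begin{align*}
\Ell_{n,\beta}&:=\{X: X\text{ is positive semidefinite},\ X_{11}=\dots=X_{nn}=1\},\\
\Cut_{n,\beta}&:=\conv\{xx^*:x\in\F^n,\ |x_1|=\dots=|x_n|=1\}\subset\Ell_{n,\beta}.
\end{align*}
The \emph{elliptope} $\Ell_{n,\beta}$ is the set of all correlation matrices. It is also the section of the trace norm ball $n\B_{1,\beta}^n$ by the matrices with unit diagonal. The set $\Cut_{n,1}$ is the \emph{cut polytope} in $\pm1$ coordinates, that is, the set of correlation matrices of $n$ symmetric random signs. Both bodies have dimension $D:=\beta n(n-1)/2$. We write $\vol$ for Lebesgue measure in the real coordinates of the entries above the diagonal.

The cut polytope is a central object of polyhedral combinatorics, metric geometry and the theory of Bell inequalities \cite{DL,Pit}, and deciding membership in it is NP-complete. The elliptope is its semidefinite relaxation \cite{GW,LP}. Volume was used to compare the cut polytope with its relaxations in \cite{DDF,KLS}. The available evidence suggests that the two bodies are far apart. The smallest dilate of $\Cut_{n,1}$ about the identity $I$ that contains $\Ell_{n,1}$ has ratio of order $\log n$ \cite{AMMN}. By the exact values in \cite{DDF}, the ratio of the volumes is about $0.54$, $0.24$ and $0.10$ for $n=3,4,5$. For large $n$, Krivine's rounding argument \cite{Kri} shows that $I+A\in\Cut_{n,1}$ whenever $A$ has zero diagonal and $\|A\|_\op\le1/2$, which bounds the ratio from below by $e^{-Cn^2}$. We know of no earlier bound of a better order. Our main result is that the ratio tends to one.

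\begin{thm}\label{thm:main}
Let $\beta\in\{1,2,4\}$. For every $\kappa>0$, as $n\to\infty$,
\[
\frac{\vol(\Cut_{n,\beta})}{\vol(\Ell_{n,\beta})}=1-O(n^{-\kappa}).
\]
Consequently,
\[
\vol(\Cut_{n,\beta})=\big(1-O(n^{-\kappa})\big)\,\pi^{D/2}\prod_{j=0}^{n-1}\frac{\Gamma(1+\frac{\beta j}2)}{\Gamma(1+\frac{\beta(n-1)}2)}
\qquad\text{and}\qquad
\vol(\Cut_{n,\beta})^{1/D}\sim e^{1/4}\sqrt{\frac{2\pi}{\beta n}}.
\]
\end{thm}

Here are two ways to read the theorem. Let $\beta=1$, let $\sigma$ be a random sign vector with $\E\sigma\sigma^*=X$, and let $Y$ be an independent symmetric random variable of variance one. Then $Y\sigma$ has correlation matrix $X$, and each of its coordinates has the law of $Y$. Thus all but a vanishing proportion of correlation matrices are compatible with every such marginal law. For $n\ge12$ there are exceptions even for uniform marginals \cite{WWW}. For $\beta=2$, the theorem says that all but a vanishing proportion of the Schur channels $\rho\mapsto(X_{ij}\rho_{ij})$ are mixtures of unitary conjugations. Exceptions exist for all $n\ge4$ \cite{LS}.

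Theorem \ref{thm:main} comes from a threshold result for random Gram matrices.

\begin{thm}\label{thm:gram}
Let $n,N\ge2$, let $v_1,\dots,v_n$ be independent and uniformly distributed unit vectors in $\F^N$, and put $X=(v_i^*v_j)_{i,j\le n}$.
\begin{itemize}
\item[(i)] If $n<\beta(N-1)$, or if $\beta=1$ and $n\le N$, then $\Pro(X\notin\Cut_{n,\beta})\le C_\kappa N^{-\kappa}$ for every $\kappa>0$.
\item[(ii)] If $n>\beta(N-1)+1$, then $\Pro(X\in\Cut_{n,\beta})=0$.
\end{itemize}
\end{thm}

In the real case the probability therefore jumps from $0$ to almost $1$ between $N=n-1$ and $N=n$. The closest earlier result known to us is due to Gonz\'alez-Guill\'en, Jim\'enez, Palazuelos and Villanueva \cite{GJPV}. They showed that for $N\ge(1+\varepsilon)n$ one off-diagonal $\frac n2\times\frac n2$ block of $X$ can be reproduced by random signs with high probability. The volume problem requires the whole matrix and $N=n+1$, where $X$ is nearly singular.

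Let us describe the proof. We put a random measure on the vectors $y\in\F^N$ with $|y|^2=N$ and $|v_i^*y|\approx1$ for all $i$. A hyperplane separating $X$ from $\Cut_{n,\beta}$ yields a traceless quadratic form $q$ which is positive on the support of this measure. We show, simultaneously for all suitably normalized $q$, that the first and third moments of $q$ are too small compared with the second for $q$ to be positive. Second moment computations over independent constraints are familiar from random partitioning and perceptron problems \cite{APZ,KKLO}, where they show that a solution exists. Here the solutions must surround a given point in a space whose dimension is of order $N^2$. To see that they do, we apply the second moment method to the spherical harmonics of low degree of the measure, after removing the first terms of its Hoeffding decomposition \cite{Hoe}. The removed terms are estimated deterministically.

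Section \ref{sec:prelim} collects the tools, and Section \ref{sec:gram} contains the main argument. In Section \ref{sec:volume} we deduce both theorems and a weak law of large numbers. Section \ref{sec:app} treats intersections with Schatten balls.

\section{Preliminaries}\label{sec:prelim}

\subsection{Some general notation}

Scalars act on $\F^N$ from the right. We identify $\F^N$ with $\R^d$, $d:=\beta N$, with scalar product $\Re(v^*w)$ and norm $|\cdot|$. Self-adjoint matrices carry the scalar product $\langle A,B\rangle=\Re\Tr(AB)$, and $\det$ is the product of the eigenvalues. The Hilbert--Schmidt and operator norms are $\|\cdot\|_\HS$ and $\|\cdot\|_\op$.

The letters $c,C$ denote positive constants. They may depend on fixed degrees and exponents, but never on $n$, on $N$ or on the parameter $\eta$ introduced below. We write $O(N^{-\infty})$ for a quantity that is $O(N^{-\kappa})$ for every $\kappa$.

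\subsection{Random correlation matrices}

For $a>-1$ one has
\begin{equation}\label{eq:Ia}
I_n(a):=\int_{\Ell_{n,\beta}}(\det X)^a\dint X=\pi^{D/2}\prod_{j=0}^{n-1}\frac{\Gamma(a+1+\frac{\beta j}2)}{\Gamma(a+1+\frac{\beta(n-1)}2)}.
\end{equation}
Let $\Pro_a$ be the probability measure on $\Ell_{n,\beta}$ with density $(\det X)^a/I_n(a)$. If $N\ge n$, the Gram matrix in Theorem \ref{thm:gram} has law
\begin{equation}\label{eq:gramlaw}
\Pro_a\qquad\text{with}\qquad a=\tfrac\beta2(N-n+1)-1.
\end{equation}
Both facts are standard \cite{FZ,Joe}. They follow from the Wishart density and its normalizing constant by the substitution $W_{ij}=\sqrt{W_{ii}W_{jj}}\,X_{ij}$. Very small events can be transferred between these measures.

\begin{lemma}\label{lem:transfer}
Fix $-1<a<a_0$. If Borel sets $B_n\subset\Ell_{n,\beta}$ satisfy $\Pro_{a_0}(B_n)=O(n^{-\infty})$, then $\Pro_a(B_n)=O(n^{-\infty})$.
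\end{lemma}

\begin{proof}
Choose $a_1\in(-1,a)$ and write $a=\theta a_0+(1-\theta)a_1$. By H\"older's inequality,
\[
\Pro_a(B_n)\le\Pro_{a_0}(B_n)^\theta\,\frac{I_n(a_0)^\theta I_n(a_1)^{1-\theta}}{I_n(a)}.
\]
Since $0<(\log\Gamma)''(x)\le x^{-1}+x^{-2}$, formula \eqref{eq:Ia} gives $(\log I_n)''\le C\log n$ on $[a_1,a_0]$. Hence the quotient is at most $n^C$.
\end{proof}

\subsection{Marginals of the sphere}

Let $\SSS:=\{y\in\F^N:|y|^2=N\}$. Integrals, scalar products and $L^2$-norms on $\SSS$ refer to the uniform probability measure. Let $N$ be large, let $y$ be uniform on $\SSS$, and let $v,w$ be unit vectors with $v^*w=r\in(-1,1)$. Then $v^*y$ and $(v^*y,w^*y)$ have the densities
\begin{align*}
p_N(t)&=c_N\Big(1-\frac{|t|^2}N\Big)_+^{\beta(N-1)/2-1},\\
p_{N,r}(s,t)&=\frac{c_N'}{(1-r^2)^{\beta/2}}\Big(1-\frac{Q_r(s,t)}N\Big)_+^{\beta(N-2)/2-1},\qquad Q_r(s,t):=\frac{|s|^2+|t|^2-2r\Re(\bar st)}{1-r^2},
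\end{align*}
where $c_N\to(\beta/2\pi)^{\beta/2}$ and $c_N'\to(\beta/2\pi)^\beta$. The same densities describe $v^*y$ and $(v^*y,v^*y')$ when $v$ is a uniform unit vector and $y,y'\in\SSS$ are fixed with $y^*y'=Nr$.

We denote by $\varpi$ the law of $r=|y^*y'|/N$ for independent uniform $y,y'\in\SSS$. Its density on $(0,1)$ is at most
\begin{equation}\label{eq:varpi}
CN^{\beta/2}r^{\beta-1}(1-r^2)^{\beta(N-1)/2-1}\le CN^{\beta/2}r^{\beta-1}e^{-Nr^2/4}.
\end{equation}
Under $\varpi$, the variable $Nr^2$ has mean $1$, and its variance tends to $2/\beta$.

\subsection{Polynomials on spheres}

We use four standard facts. For spherical harmonics we refer to \cite[Chapter 1]{DX}.

\smallskip\noindent
(P1) Let $E$ be a proper real subspace of $\R^d$ and write $y=z+z'\in E\oplus E^\perp$. The average of a polynomial over the orthogonal group of $E^\perp$ is a polynomial in $z$ and $|z'|^2$. So, on a sphere, the conditional expectation given $z$ of a polynomial of degree at most $l$ is a polynomial in $z$ of degree at most $l$.

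\smallskip\noindent
(P2) Let $f$ be a polynomial of total degree at most $l$ on a product of spheres, with values in a Euclidean space. Then $\|f\|_{L^p}\le C_{p,l}\|f\|_{L^2}$ for $p\ge2$, whatever the number and the dimensions of the spheres. This follows by tensorization from the hypercontractivity of the heat semigroup on the sphere \cite{MW}.

\smallskip\noindent
(P3) Let $P_j$ be the orthogonal projection of $L^2(\SSS)$ onto the spherical harmonics of degree $j$. This space has dimension at most $CN^j$. Hence the kernel $Z_j$ of $P_j$ satisfies $|Z_j|\le CN^j$ and $\iint Z_j^2\le CN^j$.

\smallskip\noindent
(P4) The harmonic part of a homogeneous polynomial $f$ of degree $j$ on $\R^d$ is
\[
Hf=\sum_{l\ge0}\frac{(-1)^l|y|^{2l}\Delta^lf}{\prod_{i=1}^l2i(d+2j-2-2i)}.
\]
On $\SSS$ one has $P_jf=Hf$ and $P_{j-2}f=\frac{N}{2d+4j-8}H(\Delta f)$.

\section{Random Gram matrices in the cut polytope}\label{sec:gram}

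This section is devoted to the following part of Theorem \ref{thm:gram}.

\begin{thm}\label{thm:core}
Uniformly in $n<\beta(N-1)$, the Gram matrix $X$ of $n$ independent uniform unit vectors in $\F^N$ satisfies $\Pro(X\notin\Cut_{n,\beta})=O(N^{-\infty})$.
\end{thm}

Throughout the section $n<\beta(N-1)$, so that $n\le4N$, and $N$ is sufficiently large. Let $V$ be the $n\times N$ matrix with rows $v_i^*$. Then $X=VV^*$.

\subsection{A random density on the sphere}

Fix $0<\eta\le1/N$. All estimates, including the $o(1)$ terms as $N\to\infty$, will be uniform in $\eta$. Let $\nu$ be the rotation invariant law on $\F=\R^\beta$ under which $|t|^2$ is uniform on $[1-\eta,1+\eta]$; for $\beta=1$, rotation invariant means symmetric. Let $\psi$ be the density of $\nu$ with respect to $p_N(t)\dint t$, and put $\chi:=\psi-1$. These functions are bounded and depend only on $|t|$. Define
\[
\Xi(y):=\prod_{i=1}^n\psi(v_i^*y),\qquad \Xi_k(y):=\sum_{|S|=k}\ \prod_{i\in S}\chi(v_i^*y),\qquad R_k:=\sum_{l\ge k}\Xi_l,
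\]
where $y\in\SSS$ and $S\subset\{1,\dots,n\}$. Then $\Xi\ge0$ and
\[
\Xi=1+\Xi_1+R_2=1+\Xi_1+\Xi_2+R_3 .
\]
The laws $\nu$ and $p_N(t)\dint t$ are rotation invariant with $\E|t|^2=1$, so their moments agree up to order three. By (P1),
\begin{equation}\label{eq:orth}
\int_\SSS f(y)\chi(v^*y)\dint y=0\qquad\text{if $|v|=1$ and $f$ is a polynomial of degree at most $3$.}
\end{equation}

Multiplying $y'$ by a unit scalar does not change $\psi(v^*y')$. Hence $\E\,\psi(v_1^*y)\psi(v_1^*y')=K(r)$ with $r=|y^*y'|/N$, where $K$ is the even function
\begin{equation}\label{eq:K}
K(r):=\iint\frac{p_{N,r}(s,t)}{p_N(s)p_N(t)}\,\nu(\mathrm ds)\,\nu(\mathrm dt),\qquad -1<r<1.
\end{equation}
Since the $v_i$ are independent and $\E\chi(v_i^*y)=0$, we obtain
\begin{equation}\label{eq:cov}
\E R_k(y)R_k(y')=B_k(r):=\sum_{l\ge k}\binom nl(K(r)-1)^l.
\end{equation}

\subsection{Asymptotic behaviour of $K$}

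The first lemma is the source of the threshold $\beta(N-1)$.

\begin{lemma}\label{lem:far}
For every $\delta\in(0,1)$ there is $c>0$ such that, for all large $N$ and all integers $0\le m<\beta(N-1)$,
\[
\int_\delta^1K^m\dint\varpi\le e^{-cN}.
\]
\end{lemma}

\begin{proof}
Let $0\le r<1$. For independent $s,t$ with law $\nu$ put
\[
\xi:=\frac{\Re(\bar st)}{|s||t|},\qquad u:=\frac{1-r\xi}{1-r^2}.
\]
Then $\xi$ is distributed as a coordinate of a uniform unit vector in $\R^\beta$, and $Q_r(s,t)\ge2|s||t|u\ge2(1-\frac1N)u$. Moreover $c_N'/(p_N(s)p_N(t))=e^\beta+o(1)$. Using $1-x\le e^{-x}$ in \eqref{eq:K}, we find a sequence $\lambda=\lambda_N\to1$ such that
\[
K(r)\le(1+o(1))(1-r^2)^{-\beta/2}\,\E e^{\beta(1-\lambda u)}=(1+o(1))(1-r^2)^{-\beta/2}\,\E\big[u^{-\beta}g(\lambda u)^\beta\big],
\]
where $g(x):=xe^{1-x}$.

For every Borel function $h\ge0$,
\[
\E\big[u^{-\beta}h(u)\big]=(1-r^2)^{(\beta-1)/2}\,\E\Big[(1+r\xi)\,h\Big(\frac1{1+r\xi}\Big)\Big].
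\]
For $\beta=1$ this holds because $\xi=\pm1$ and so $u=1/(1+r\xi)$. For $\beta>1$ the density of $\xi$ is proportional to $(1-\xi^2)^{(\beta-3)/2}$. The identity then follows from the substitution $\xi=(\zeta+r)/(1+r\zeta)$, under which
\[
u=\frac1{1+r\zeta},\qquad \frac{1-\xi^2}{1-\zeta^2}=\frac{\mathrm d\xi}{\mathrm d\zeta}=\frac{1-r^2}{(1+r\zeta)^2}.
\]
Since $g(\lambda x)\to g(x)$ uniformly in $x>0$, we conclude that, uniformly in $r$,
\[
\sqrt{1-r^2}\,K(r)\le\phi(r)+o(1),\qquad \phi(r):=\E\Big[(1+r\xi)\,g\Big(\frac1{1+r\xi}\Big)^\beta\Big].
\]
With $g(\infty):=0$, the function $\phi$ is continuous on $[0,1]$. We have $g(x)<1$ for $x\ne1$, and $\E(1+r\xi)=1$. Thus $\phi<1$ on $(0,1]$. It follows that there is $\theta<1$ with $K(r)\le\theta(1-r^2)^{-1/2}$ for $\delta\le r<1$ and all large $N$.

Put $M:=\beta(N-1)-1\ge m$. By \eqref{eq:varpi},
\[
\int_\delta^1K^m\dint\varpi\le CN^2\theta^m(1-\delta^2)^{(M-m)/2}\int_0^1\frac{\mathrm dr}{\sqrt{1-r^2}}\le CN^2\max\big\{\theta,\sqrt{1-\delta^2}\big\}^M.\qedhere
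\]
\end{proof}

\begin{lemma}\label{lem:near}
Let $T_l$ be the Taylor polynomial of order $l$ of $K-1$ at $0$. For fixed $l$ and $p<\infty$,
\[
\|K\|_{L^p(\varpi)}\le C,\qquad\|K-1-T_l\|_{L^2(\varpi)}\le CN^{-(l+1)/2}.
\]
Moreover, $|K(r)-1|\le C(r^4+N^{-2})$ for $0\le r\le1/2$.
\end{lemma}

\begin{proof}
For $|r|\le1/2$ and $s,t$ in the support of $\nu$, the function $Q_r(s,t)$ and each of its derivatives in $r$ are bounded. By \eqref{eq:K}, the function $K$ and each of its derivatives are therefore bounded on $[-\frac12,\frac12]$, uniformly in $N$ and $\eta$. The first two estimates follow from Taylor's theorem and \eqref{eq:varpi} on $[0,\frac12]$, and from Lemma \ref{lem:far} on $(\frac12,1)$.

As $K$ is even, we can write $T_3(r)=\alpha+\alpha'Nr^2$. For fixed $y$ this is a quadratic polynomial in $y'$. So \eqref{eq:orth} shows that $K-1$ is orthogonal to $T_3$ in $L^2(\varpi)$. Consequently
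\[
c(|\alpha|+|\alpha'|)\le\|T_3\|_{L^2(\varpi)}\le\|K-1-T_3\|_{L^2(\varpi)}\le CN^{-2}.
\]
On $[0,\frac12]$ this gives $|K(r)-1|\le C(N^{-2}+r^2N^{-1}+r^4)$, which implies the last claim.
\end{proof}

\subsection{The remainders $R_k$}

\begin{lemma}\label{lem:rem}
Let $j\in\{0,2,4,6\}$. For every fixed $k\ge1$,
\begin{equation}\label{eq:L2}
\E\|P_jR_k\|_2^2\le CN^{j/2-k}.
\end{equation}
Moreover, for $k\in\{2,3\}$, with probability $1-O(N^{-\infty})$,
\begin{equation}\label{eq:good1}
\|P_jR_k\|_2\le N^{j/4-k/2+1/8}.
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{eq:cov}, the left-hand side of \eqref{eq:L2} equals $\iint Z_j(y,y')B_k(r)\dint y\dint y'$. We have $|B_k|\le(n|K-1|)^ke^{n|K-1|}$. For $r\le\delta\le\frac12$, Lemma \ref{lem:near} gives
\[
n|K-1|\le\frac CN\big((Nr^2)^2+1\big)\le C\delta^2Nr^2+C.
\]
Fix $\delta$ so small that $2C\delta^2\le1/8$. Then \eqref{eq:varpi} yields $\int_0^\delta B_k^2\dint\varpi\le CN^{-2k}$. By (P3) and the Cauchy--Schwarz inequality, the region $r\le\delta$ contributes at most $CN^{j/2-k}$. In the region $r>\delta$ we use $|Z_j|\le CN^6$ and
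\[
|B_k|\le K^n+\sum_{l<k}n^l(K+1)^l.
\]
Its contribution is exponentially small by Lemma \ref{lem:far}. This proves \eqref{eq:L2}.

For \eqref{eq:good1} we approximate $Y:=P_jR_k$ by a polynomial in $V$. Fix integers $m>k$ and $l$. Let $\tilde\chi$ be the orthogonal projection of $\chi$ in $L^2(p_N)$ onto the polynomials of degree at most $l$. It depends only on $|t|$ and has mean zero. By (P1), $\tilde\chi(v^*y)$ is the projection of $\chi(v^*y)$ onto the polynomials of degree at most $l$, both as a function of $v$ and as a function of $y$. Hence
\[
L(r):=\E\,\tilde\chi(v_1^*y)\tilde\chi(v_1^*y')=\E\,\chi(v_1^*y)\tilde\chi(v_1^*y'),
\]
and, as a function of $y'$, this is the projection of $K(r)-1$ onto the polynomials of degree at most $l$. Being even, $T_l(r)$ is such a polynomial. So Lemma \ref{lem:near} and (P2) give
\[
\|K-1-L\|_{L^2(\varpi)}\le CN^{-l/2},\qquad\|L\|_{L^p(\varpi)}\le C\quad\text{for every fixed $p$.}
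\]

Put
\[
\tilde Y:=P_j\sum_{k\le|S|<m}\ \prod_{i\in S}\tilde\chi(v_i^*y).
\]
The two expressions for $L$ show that $\E\langle Y-\tilde Y,\tilde Y\rangle=0$. Therefore $\E\|\tilde Y\|_2^2\le CN^{j/2-k}$ and
\begin{align*}
\E\|Y-\tilde Y\|_2^2&=\E\|P_jR_m\|_2^2+\sum_{k\le i<m}\binom ni\iint Z_j\,\big[(K-1)^i-L^i\big]\\
&\le CN^{3-m}+CN^{6+m-l/2}.
\end{align*}
In the last step we used \eqref{eq:L2}, the bound $|a^i-b^i|\le i|a-b|(|a|+|b|)^{i-1}$ and the Cauchy--Schwarz inequality. Now $\tilde Y$ is a polynomial of degree at most $lm$ in $(v_1,\dots,v_n)$, and the right-hand side of \eqref{eq:good1} is at least $N^{-3/2}$. By (P2) and Markov's inequality, \eqref{eq:good1} fails with probability at most
\[
C\big(N^{-p/8}+N^{6-m}+N^{9+m-l/2}\big)
\]
for every fixed $p\ge2$. It remains to take first $p$ and $m$, and then $l$, large.
\end{proof}

\subsection{The terms $\Xi_1$ and $\Xi_2$}

The first two terms are too large to be handled by \eqref{eq:L2}. We use instead that each of their summands sees a harmonic polynomial only through its restriction to a line or a plane. For a real subspace $E$ write $\|f\|_E:=\max\{|f(z)|:z\in E,\ |z|=1\}$.

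\begin{lemma}\label{lem:local}
There is a sequence $\varepsilon_N\to0$ with the following property. If $f$ is a homogeneous harmonic polynomial of degree $4$ or $6$, and $v,w$ are unit vectors with $|v^*w|\le N^{-1/4}$, then
\[
\Big|\int_\SSS f(y)\chi(v^*y)\dint y\Big|\le C\|f\|_{v\F},\qquad
\Big|\int_\SSS f(y)\chi(v^*y)\chi(w^*y)\dint y\Big|\le\varepsilon_N\|f\|_{v\F+w\F}.
\]
\end{lemma}

\begin{proof}
Multiplying $w$ by a unit scalar, we may assume that $r=v^*w$ is real. Let $E$ be $v\F$ or $v\F+w\F$, respectively, and let $e\le8$ be its real dimension. The factors $\chi$ depend only on the component $z\in E$ of $y=z+z'$. So we may replace $f$ by its average over the orthogonal group of $E^\perp$.

This average has the form $\sum_l|z'|^{2l}f_l(z)$ with $f_0=f|_E$. It is harmonic, which means that
\[
\Delta f_{l-1}+2l(d-e+2l-2)f_l=0,\qquad l\ge1.
\]
Hence the coefficients of $f_l$ are at most $CN^{-l}\|f\|_E$ in absolute value. On $\SSS$ we have $|z'|^2=N-|z|^2$. There the average is thus a polynomial in $z$ of degree at most $6$, with coefficients bounded by $C\|f\|_E$. The same holds in the coordinates $s=v^*y$ and $t=w^*y$, since $|z|^2$ equals $|s|^2$ or $Q_r(s,t)$. The first estimate follows, because $\nu$ and $p_N$ have bounded sixth moments.

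For the second estimate it suffices to show that the moments of order at most $6$ of the signed measure $\chi(s)\chi(t)p_{N,r}(s,t)\dint s\dint t$ tend to zero. Let $\omega$ be the uniform law on the unit sphere of $\F$, and let $\gamma$ be the rotation invariant Gaussian law on $\F$ with $\E|t|^2=1$. As $N\to\infty$, we have $\nu\to\omega$, while $p_N$ and $p_{N,r}$ converge locally uniformly to the densities of $\gamma$ and $\gamma\otimes\gamma$. Also $p_{N,r}(s,t)\le Ce^{-c(|s|^2+|t|^2)}$. Insert $\chi(s)\dint s=\nu(\mathrm ds)/p_N(s)-\mathrm ds$, do the same for $t$, and expand. By dominated convergence, the moments converge to those of $(\omega-\gamma)\otimes(\omega-\gamma)$. A monomial of degree at most $6$ has degree at most $3$ in $s$ or in $t$, and $\omega-\gamma$ annihilates polynomials of degree at most $3$. So all these limits vanish.
\end{proof}

We next define the event on which we shall work. Write the $v_i$ as normalized Gaussian vectors. The standard tail bounds for the norms of Gaussian vectors and matrices, together with \eqref{eq:varpi}, show that for an absolute constant $C_0$,
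\begin{equation}\label{eq:good2}
\|V\|_\op\le C_0\qquad\text{and}\qquad\max_{i\ne j}|v_i^*v_j|\le N^{-1/4}
\end{equation}
with probability $1-O(N^{-\infty})$. Let $\mathscr G_\eta$ be the event that \eqref{eq:good2} and the eight inequalities \eqref{eq:good1} hold. Then
\begin{equation}\label{eq:Geta}
\sup_{0<\eta\le1/N}\Pro(\mathscr G_\eta^c)=O(N^{-\infty}).
\end{equation}
In the next lemma the matrix $A$ may depend on $V$ in an arbitrary way.

\begin{lemma}\label{lem:moments}
On $\mathscr G_\eta$ the following holds. Let $A\in\mathscr H_N(\F)$ satisfy
\[
\Tr A=0,\qquad\|A\|_\HS=1,\qquad v_i^*Av_i=0\quad(1\le i\le n).
\]
Put $q(y):=y^*Ay$ and $M_m:=\int_\SSS q^m\,\Xi\dint y$. Then
\[
|M_1|\le CN^{-3/8},\qquad M_2\ge\tfrac13,\qquad|M_3|\le CN^{1/8}.
\]
\end{lemma}

\begin{proof}
The polynomial $q$ is harmonic, and $\int_\SSS q^2=2N/(\beta N+2)$. By (P2), the $L^2$-norms of $q$, $q^2$ and $q^3$ are bounded. A direct computation gives
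\begin{gather*}
\Delta q^2=8|Ay|^2,\qquad\Delta^2q^2=16\beta,\\
\Delta q^3=24q|Ay|^2,\qquad\Delta^2q^3=48\beta q+192\,y^*A^3y,\qquad\Delta^3q^3=384\beta\Tr A^3.
\end{gather*}
Let $f$ be either $H(q^2)$ or $H(q^3)$. By (P4), every unit vector $z$ satisfies
\begin{equation}\label{eq:fz}
|f(z)|\le C\big(q(z)^2+N^{-1}|Az|^2+N^{-2}\big).
\end{equation}

Put $a_{ij}:=|v_i^*Av_j|$ and $b_i:=|Av_i|^2$. By \eqref{eq:good2},
\[
\sum_{i,j}a_{ij}^2=\|VAV^*\|_\HS^2\le C_0^4,\qquad\sum_ib_i=\|AV^*\|_\HS^2\le C_0^2.
\]
For a unit vector $z\in v_i\F$ we have $q(z)=0$ and $|Az|^2=b_i$. If $z=v_is+v_jt$ is a unit vector and $i\ne j$, then $|s|^2+|t|^2\le2$. Hence $|q(z)|\le2a_{ij}$ and $|Az|^2\le2(b_i+b_j)$. Since $n\le4N$, estimate \eqref{eq:fz} yields
\[
\sum_i\|f\|_{v_i\F}\le\frac CN,\qquad\sum_{i<j}\|f\|_{v_i\F+v_j\F}\le C.
\]
Lemma \ref{lem:local} now shows that
\begin{equation}\label{eq:low1}
\langle P_4q^2,\Xi_1+\Xi_2\rangle=o(1),\qquad\langle P_6q^3,\Xi_1+\Xi_2\rangle=o(1).
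\end{equation}
Further, $\Delta q^3$ vanishes on each $v_i\F$, so (P4) gives $\|H(\Delta q^3)\|_{v_i\F}\le C/N$. By (P4) and Lemma \ref{lem:local},
\begin{equation}\label{eq:low2}
|\langle P_4q^3,\Xi_1\rangle|\le C.
\end{equation}

By \eqref{eq:orth} we have $P_0\Xi_1=P_2\Xi_1=0$. Therefore
\begin{align*}
M_1&=\langle q,P_2R_2\rangle,\\
M_2&=\int_\SSS q^2+\langle q^2,(P_0+P_2)R_2+P_4R_3\rangle+\langle P_4q^2,\Xi_1+\Xi_2\rangle,\\
M_3&=\int_\SSS q^3+\langle q^3,(P_0+P_2+P_4)R_2+P_6R_3\rangle+\langle P_4q^3,\Xi_1\rangle+\langle P_6q^3,\Xi_1+\Xi_2\rangle.
\end{align*}
By \eqref{eq:good1}, the norms of $P_0R_2$, $P_2R_2$ and $P_4R_3$ are at most $N^{-3/8}$, and those of $P_4R_2$ and $P_6R_3$ are at most $N^{1/8}$. Together with \eqref{eq:low1} and \eqref{eq:low2}, this gives the bounds for $M_1$ and $M_3$, as well as $M_2=2/\beta+o(1)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:core}}

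Fix a realization of $V$ for which $X\notin\Cut_{n,\beta}$. By separation, there is $J\in\mathscr H_n(\F)$ such that
\begin{equation}\label{eq:sep}
x^*Jx>\langle J,X\rangle
\end{equation}
whenever $|x_1|=\dots=|x_n|=1$. Consider the traceless matrix
\[
A:=V^*JV-\frac{\langle J,X\rangle}N\,I.
\]
Adding a real diagonal matrix to $J$ preserves \eqref{eq:sep}. In this way we can add to $A$ any real linear combination of the matrices $v_iv_i^*-I/N$. We may thus assume that $A$ is orthogonal to all of them, that is, $v_i^*Av_i=0$ for all $i$.

By compactness, there is $\eta_0=\eta_0(V)\in(0,1/N]$ such that \eqref{eq:sep} remains true whenever all $|x_i|^2$ lie in $[1-\eta_0,1+\eta_0]$. Let $\eta\le\eta_0$. Taking $x=Vy$, we get
\[
q(y):=y^*Ay=(Vy)^*J(Vy)-\langle J,X\rangle>0\qquad\text{for all $y\in\SSS$ with $\Xi(y)>0$.}
\]

Suppose that $\mathscr G_\eta$ occurs. Then $\int_\SSS\Xi=1+P_0R_2>0$, so such points $y$ exist and $A\ne0$. Rescale $J$ so that $\|A\|_\HS=1$. Since $q\,\Xi\ge0$, the Cauchy--Schwarz inequality and Lemma \ref{lem:moments} give
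\[
\tfrac19\le M_2^2\le M_1M_3\le CN^{-1/4}.
\]
This is impossible once $N$ exceeds an absolute constant.

For such $N$, every realization with $X\notin\Cut_{n,\beta}$ therefore lies in $\mathscr G_{1/k}^c$ for all large $k$. By Fatou's lemma and \eqref{eq:Geta},
\[
\Pro(X\notin\Cut_{n,\beta})\le\liminf_{k\to\infty}\Pro(\mathscr G_{1/k}^c)=O(N^{-\infty}).
\]
This proves the theorem. \hfill$\Box$

\section{Asymptotic volume and a weak law of large numbers}\label{sec:volume}

\subsection{Proofs of Theorems \ref{thm:main} and \ref{thm:gram}}

We first extend Theorem \ref{thm:core} to all the measures $\Pro_a$.

\begin{cor}\label{cor:Pa}
For every fixed $a>-1$ one has $\Pro_a(\Ell_{n,\beta}\setminus\Cut_{n,\beta})=O(n^{-\infty})$.
\end{cor}

\begin{proof}
Fix an integer $m\ge2$ with $a_0:=\frac\beta2(m+1)-1>a$. For $N=n+m$ we have $n<\beta(N-1)$. So Theorem \ref{thm:core} and \eqref{eq:gramlaw} give the claim for $a_0$, and Lemma \ref{lem:transfer} gives it for $a$.
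\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Take $a=0$ in Corollary \ref{cor:Pa} and in \eqref{eq:Ia}. The last assertion follows from Stirling's formula, which gives
\[
\log I_n(0)=D\Big(\frac14+\frac12\log\frac{2\pi}{\beta n}\Big)+O(n\log n).\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:gram}]
The cases of (i) not covered by Theorem \ref{thm:core} are $\beta=1$ and $N\in\{n,n+1\}$. By \eqref{eq:gramlaw}, they are the cases $a=-\frac12$ and $a=0$ of Corollary \ref{cor:Pa}.

For (ii), suppose that $X=VV^*\in\Cut_{n,\beta}$. Every $x$ that occurs with positive weight in a convex decomposition of $X$ lies in the range of $V$. So there are a unit vector $y$ and $\rho\in(0,1]$ with $|v_i^*y|=\rho$ for all $i$. If $\rho=1$, all $v_i$ lie on one line, which has probability zero. The triples $(V,y\F,\rho)$ with $\rho<1$ that satisfy these equations form a manifold of dimension
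\[
\beta(N-1)+1+n(\beta N-2)<n(\beta N-1).
\]
Its projection to the space of all $V$, which has dimension $n(\beta N-1)$, is a null set.
\end{proof}

\begin{rmk}
We do not determine the true order of the error in Theorem \ref{thm:main}. For $\beta=1$ it is at least $e^{-Cn}$. Indeed, by \eqref{eq:gramlaw} a $3\times3$ principal submatrix of a uniform point in $\Ell_{n,1}$ has density proportional to $\det^{(n-3)/2}$, and $\Ell_{3,1}\setminus\Cut_{3,1}$ has interior points. For $\beta\in\{2,4\}$, Theorem \ref{thm:gram} also leaves open the two values $n=\beta(N-1)$ and $n=\beta(N-1)+1$.
\end{rmk}

\subsection{Random sampling in the cut polytope}

From now on $\beta=1$. Let $\|\cdot\|_q$ be the Schatten $q$-norm, and put
\[
m_q:=\bigg(\int_0^4|x-1|^q\,\frac1{2\pi}\sqrt{\frac{4-x}x}\dint x\bigg)^{1/q}\quad(1\le q<\infty),\qquad m_\infty:=3.
\]
The next statement plays the role that the representation of Schechtman and Zinn \cite{SZ} plays for $\ell_p^n$-balls.

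\begin{cor}\label{cor:wlln}
Let $Z_n$ be uniformly distributed in $\Cut_{n,1}$, and let $X_n$ be the Gram matrix of $n$ independent uniform unit vectors in $\R^{n+1}$. The total variation distance between the laws of $Z_n$ and $X_n$ is $O(n^{-\infty})$. Moreover, for $1\le q\le\infty$,
\[
n^{-1/q}\|Z_n-I\|_q\stackrel{\Pro}{\longrightarrow}m_q.
\]
\end{cor}

\begin{proof}
By \eqref{eq:gramlaw}, $X_n$ is uniform in $\Ell_{n,1}$. So the first claim is Theorem \ref{thm:main}.

Let $G$ be a standard Gaussian $n\times(n+1)$ matrix, let $W=GG^*/(n+1)$, and let $\Lambda$ be the diagonal part of $W$. We can realize $X_n$ as $\Lambda^{-1/2}W\Lambda^{-1/2}$. In probability, $\|\Lambda-I\|_\op\to0$, and $\|W\|_\op\to4$ by \cite{Gem}. Hence $\|X_n-W\|_\op\to0$. The second claim now follows from the Marchenko--Pastur theorem \cite{MP} for $W$.
\end{proof}

\section{Application to high-dimensional intersections}\label{sec:app}

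We close with the counterpart of the intersection theorems of \cite{KPT,SS}. Let $\mathscr H_n^\circ$ be the space of real symmetric matrices with zero diagonal. Denote by $\D_{\mathrm{cut}}^n$ and $\D_q^n$ the dilates of unit volume of $\Cut_{n,1}-I$ and $\B_{q,1}^n\cap\mathscr H_n^\circ$, respectively. Writing $\vol_\HS$ for the volume induced by the Hilbert--Schmidt norm, we recall from \cite[Theorem 3.1]{KPT} that
\begin{equation}\label{eq:KPT}
\vol_\HS(\B_{q,1}^n)^{2/n^2}\sim n^{-\frac1q-\frac12}\,\Delta(q)\sqrt{4\pi}\,e^{3/4},\qquad
\Delta(q)=\frac12\bigg(\frac{q\sqrt\pi\,\Gamma(\frac q2)}{\sqrt e\,\Gamma(\frac{q+1}2)}\bigg)^{1/q},
\end{equation}
where $\Delta(\infty)=\frac12$.

\begin{thm}
Let $1\le q\le\infty$ and $t>0$. Then
\[
\vol(\D_{\mathrm{cut}}^n\cap t\,\D_q^n)\stackrel{n\to\infty}{\longrightarrow}
\begin{cases}
0&:t<\sqrt e\,\Delta(q)\,m_q\\
1&:t>\sqrt e\,\Delta(q)\,m_q.
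\end{cases}
\]
In particular, the threshold is $e^{1/4}$ for $q=2$ and $\frac32\sqrt e$ for $q=\infty$.
\end{thm}

\begin{proof}
The orthogonal projection of $\B_{q,1}^n$ onto the diagonal matrices is the unit ball $\B_q^n$ of $\ell_q^n$. By Brunn's concavity principle and the Rogers--Shephard inequality \cite{RS},
\[
\vol_\HS(\B_{q,1}^n)\le\vol_n(\B_q^n)\,\vol_\HS(\B_{q,1}^n\cap\mathscr H_n^\circ)\le\binom{D+n}n\vol_\HS(\B_{q,1}^n).
\]
So the volumes of $\B_{q,1}^n$ and of its section differ by a factor $e^{O(n\log n)}$. On $\mathscr H_n^\circ$ we have $\vol_\HS=2^{D/2}\vol$. Theorem \ref{thm:main} and \eqref{eq:KPT} therefore give
\[
\rho_n:=\bigg(\frac{\vol(\Cut_{n,1})}{\vol(\B_{q,1}^n\cap\mathscr H_n^\circ)}\bigg)^{1/D}\sim\frac{n^{1/q}}{\sqrt e\,\Delta(q)}.
\]
Finally, $\vol(\D_{\mathrm{cut}}^n\cap t\,\D_q^n)=\Pro(\|Z_n-I\|_q\le t\rho_n)$, and Corollary \ref{cor:wlln} applies.
\end{proof}

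\begin{thebibliography}{99}

\bibitem{AMMN} N. Alon, K. Makarychev, Y. Makarychev, and A. Naor. Quadratic forms on graphs. \emph{Invent. Math.}, 163:499--522, 2006.

\bibitem{APZ} B. Aubin, W. Perkins, and L. Zdeborov\'a. Storage capacity in symmetric binary perceptrons. \emph{J. Phys. A}, 52:294003, 2019.

\bibitem{DX} F. Dai and Y. Xu. \emph{Approximation Theory and Harmonic Analysis on Spheres and Balls}. Springer, New York, 2013.

\bibitem{DDF} A. Deza, M. Deza, and K. Fukuda. On skeletons, diameters and volumes of metric polyhedra. In \emph{Combinatorics and Computer Science}, Lecture Notes in Comput. Sci. 1120, pages 112--128. Springer, 1996.

\bibitem{DL} M. Deza and M. Laurent. \emph{Geometry of Cuts and Metrics}. Springer, Berlin, 1997.

\bibitem{FZ} P. J. Forrester and J. Zhang. Parametrising correlation matrices. \emph{J. Multivariate Anal.}, 178:104619, 2020.

\bibitem{Gem} S. Geman. A limit theorem for the norm of random matrices. \emph{Ann. Probab.}, 8:252--261, 1980.

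\bibitem{GW} M. X. Goemans and D. P. Williamson. Improved approximation algorithms for maximum cut and satisfiability problems using semidefinite programming. \emph{J. ACM}, 42:1115--1145, 1995.

\bibitem{GJPV} C. E. Gonz\'alez-Guill\'en, C. H. Jim\'enez, C. Palazuelos, and I. Villanueva. Sampling quantum nonlocal correlations with high probability. \emph{Comm. Math. Phys.}, 344:141--154, 2016.

\bibitem{Hoe} W. Hoeffding. A class of statistics with asymptotically normal distribution. \emph{Ann. Math. Statist.}, 19:293--325, 1948.

\bibitem{Joe} H. Joe. Generating random correlation matrices based on partial correlations. \emph{J. Multivariate Anal.}, 97:2177--2189, 2006.

\bibitem{KPT} Z. Kabluchko, J. Prochno, and C. Th\"ale. Intersection of unit balls in classical matrix ensembles. arXiv:1804.03466, 2018.

\bibitem{KKLO} N. Karmarkar, R. M. Karp, G. S. Lueker, and A. M. Odlyzko. Probabilistic analysis of optimum partitioning. \emph{J. Appl. Probab.}, 23:626--645, 1986.

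\bibitem{KLS} C.-W. Ko, J. Lee, and E. Steingr\'imsson. The volume of relaxed Boolean-quadric and cut polytopes. \emph{Discrete Math.}, 163:293--298, 1997.

\bibitem{Kri} J.-L. Krivine. Constantes de Grothendieck et fonctions de type positif sur les sph\`eres. \emph{Adv. Math.}, 31:16--30, 1979.

\bibitem{LS} L. J. Landau and R. F. Streater. On Birkhoff's theorem for doubly stochastic completely positive maps of matrix algebras. \emph{Linear Algebra Appl.}, 193:107--127, 1993.

\bibitem{LP} M. Laurent and S. Poljak. On a positive semidefinite relaxation of the cut polytope. \emph{Linear Algebra Appl.}, 223/224:439--461, 1995.

\bibitem{MP} V. A. Marchenko and L. A. Pastur. Distribution of eigenvalues for some sets of random matrices. \emph{Math. USSR-Sb.}, 1:457--483, 1967.

\bibitem{MW} C. E. Mueller and F. B. Weissler. Hypercontractivity for the heat semigroup for ultraspherical polynomials and on the $n$-sphere. \emph{J. Funct. Anal.}, 48:252--283, 1982.

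\bibitem{Pit} I. Pitowsky. Correlation polytopes: their geometry and complexity. \emph{Math. Programming}, 50:395--414, 1991.

\bibitem{RS} C. A. Rogers and G. C. Shephard. Convex bodies associated with a given convex body. \emph{J. London Math. Soc.}, 33:270--281, 1958.

\bibitem{SS} G. Schechtman and M. Schmuckenschl\"ager. Another remark on the volume of the intersection of two $L_p^n$ balls. In \emph{Geometric Aspects of Functional Analysis}, Lecture Notes in Math. 1469, pages 174--178. Springer, 1991.

\bibitem{SZ} G. Schechtman and J. Zinn. On the volume of the intersection of two $L_p^n$ balls. \emph{Proc. Amer. Math. Soc.}, 110:217--224, 1990.

\bibitem{Son} M. Sonnleitner. Next-order asymptotics for the volume of Schatten balls. arXiv:2512.04933, 2025.

\bibitem{ST} M. Sonnleitner and C. Th\"ale. A note on critical intersections of classical and Schatten $p$-balls. arXiv:2308.10635, 2023.

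\bibitem{WWW} B. Wang, R. Wang, and Y. Wang. Compatible matrices of Spearman's rank correlation. \emph{Statist. Probab. Lett.}, 151:67--72, 2019.

\bibitem{WZ} S. Wang and Q. Zeng. Volume asymptotics of Schatten ball intersection and difference. arXiv:2611.41258, 2026.

\end{thebibliography}

\end{document}
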